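\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\epsilon}
\newcommand{\caC}{\mathcal C}
\newcommand{\caD}{\mathcal D}
\newcommand{\caE}{\mathcal E}
\newcommand{\caG}{\mathcal G}
\newcommand{\caL}{\mathcal L}
\newcommand{\caM}{\mathcal M}
\newcommand{\caN}{\mathcal N}
\newcommand{\caS}{\mathcal S}
\newcommand{\tri}{\operatorname{tri}}

\title{Generalized KPZ equation from Hamiltonian dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the stationary KPZ equation, and its multi-component version with an arbitrary totally symmetric coupling, from Newton's equations. The mechanical system is a closed elastic string carrying a periodic array of anharmonic springs, in a limit of low temperature and weak asymmetry. The only randomness is the Gibbs distribution of the initial state. The noise and the viscosity are produced by the dynamics.
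\end{abstract}

\maketitle

\section{Introduction}

Nonlinear fluctuating hydrodynamics \cite{Sp14} describes the long wave equilibrium fluctuations of a one dimensional mechanical system by stochastic PDE's of the form
\begin{equation}\label{sbe}
\partial_tu=\nu\partial_x^2u+\partial_xM(u,u)+\sqrt{2\nu}\,\partial_x\Xi .
\end{equation}
Here $u(t,x)\in\R^n$ collects the modes that travel at a given velocity, seen in their own frame. The map $M$ is bilinear, $M(u,u)_\alpha=\sum M^{(\alpha)}_{\beta\gamma}u_\beta u_\gamma$, and $\Xi$ is space time white noise. The quadratic term comes from the Euler equations. The viscosity and the noise are added by hand to represent all other degrees of freedom.

A primitive of $u$ solves the KPZ equation if $n=1$ and the generalized KPZ equation if $n>1$. The first was solved by Hairer \cite{H}. Kupiainen and Marcozzi \cite{KM} proved local well posedness of the second, and found a logarithmic counter term which vanishes when $M^{(\alpha)}_{\beta\gamma}$ is totally symmetric. In that case white noise is invariant for \eqref{sbe} \cite{FH}, as befits a system in thermal equilibrium.

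These results give a meaning to \eqref{sbe}, and leave open whether it follows from mechanics. The derivations known to us start from a microscopic dynamics which is already random: particle systems \cite{BG,GJ,BFS}, stochastic PDE's \cite{HQ}, or anharmonic chains with added noise \cite{HO}. One can imitate such noise by attaching an infinite harmonic reservoir to every site \cite{FKM}. For closed one dimensional Hamiltonian systems, however, the theory has remained phenomenological; see \cite{CD} for a recent account.

The obstacle is the time scale. If the nonlinearity has strength $\ep$, dissipation sets in at the kinetic time $\ep^{-2}$, and \eqref{sbe} can emerge only much later. For nonlinear waves the kinetic time has been reached in dimensions three and higher \cite{LS,DH}. In one dimension the available expansions stop before it \cite{V,GLM}.

In this paper we derive \eqref{sbe}, for every $n$ and every totally symmetric $M$, from a one dimensional, momentum conserving Hamiltonian with finite range interactions. To our knowledge this is the first such derivation, also for $n=1$.

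The main idea is that \emph{the fastest wave always runs into fresh equilibrium}. An observer who moves with it cannot have been influenced by what now lies ahead, apart from a thin layer. In a Gibbs state, what lies ahead is independent of what lies behind. This gives an approximate Markov property, whose memory time is only slightly larger than $\ep^{-1}$. Over such a time, six orders of perturbation theory are enough. The Markov property then carries us a power of $\ep$ beyond the kinetic time. We never need to know what the rest of the system does meanwhile, and no ergodic hypothesis is made.

Several ingredients come from earlier work. That fast particles bring fresh randomness underlies the mechanical model of Brownian motion in \cite{DGL}. That a wave front in a prescribed random medium acquires a viscosity was shown in \cite{FGN}. Propagation bounds in equilibrium go back to \cite{MPPT}, and the use of stationarity to stop an expansion is taken from \cite{LS,BGSS}. The last step relies on the theory of energy solutions \cite{GJ,GuJ,GP18,GP20}.

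The paper is organized as follows. Section 2 contains the model and the result. The Markov property is proved in Section 3. In Section 4 we compute the evolution over one memory time, and in Section 5 we iterate it. The theorem is proved in Section 6, and the bounds on Feynman graphs used in Section 4 are proved in Section 7. Two lemmas of a standard nature are left to the appendices.

\section{The mechanical model and main result}

We consider a closed string of integer length $\Lambda$ with displacement $q=(q_1,q_2,q_3)\in\R^n\times\R^n\times\R$. The three polarizations have wave speeds
$$1=c_1>c_2>c_3>0 .$$
Neighbouring integer points are joined by anharmonic springs. The energy is
\begin{equation}\label{ham}
H=\frac12\int_0^\Lambda\sum_{i=1}^3\big(|\dot q_i|^2+c_i^2|\partial_xq_i|^2\big)dx+\sum_{j=0}^{\Lambda-1}U\big(q(j+1)-q(j)\big),
\end{equation}
where $\dot q$ and $\partial_xq$ are $\Lambda$-periodic. We take $U=U_0+aU_1$. The functions $U_0,U_1$ are smooth, bounded together with all their derivatives, and
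\begin{equation}\label{pot}
\begin{gathered}
U_0(r)=g\,(r_1\cdot r_2)\,r_3+O(|r|^5),\qquad U_0(r)\ge-\tfrac15\textstyle\sum_ic_i^2|r_i|^2,\\
U_1(r)=-\tfrac{2^{3/2}}3\,r_1\cdot M(r_1,r_1)+O(|r|^4),
\end{gathered}
\end{equation}
with $g\ne0$ and $M$ totally symmetric. For $n=1$ one may take $U_0=g\sin r_1\sin r_2\sin r_3$ with $0<g\le 2c_2/5$, and a multiple of $\sin^3r_1$ for $U_1$.

Let the temperature be $\ep^2$. Introduce the right and left moving waves
$$\psi_i^\pm=\frac{c_i\partial_xq_i\mp\dot q_i}{\sqrt2\,\ep},$$
the rescaled potential $V(R)=\ep^{-2}U(\ep R)$, and the rescaled extensions
$$R_j=(X_j,Y_j,Z_j)=\Big(\frac{(\psi_i^++\psi_i^-)(e_j)}{\sqrt2\,c_i}\Big)_{i=1,2,3},$$
where $e_j$ is the indicator of the cell $[j,j+1)$. Newton's equations become
\begin{equation}\label{newton}
\partial_t\psi_i^\pm\pm c_i\partial_x\psi_i^\pm=\mp2^{-1/2}\sum_j\partial_iV(R_j)\,\partial_xe_j .
\end{equation}
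Let $\mu_0$ be the law under which all components of $\psi$ are independent white noises on the circle. The Gibbs measure is
$$d\mu=\mathrm{const}\cdot\prod_je^{-V(R_j)}\,d\mu_0 .$$
The flow of \eqref{newton} is global and preserves $\mu$ (Lemma \ref{lem:flow}). We sample $\psi(0)$ from $\mu$.

The scaling is fixed by an exponent $\kappa>0$:
\begin{equation}\label{scaling}
\ell=\ep^{-\kappa},\qquad a=\ep\,\ell^{-1/2},\qquad\Lambda=\lceil\ep^{-3}\rceil .
\end{equation}
With $\tri(x)=(1-|x|)_+$, the covariances of the extensions for $U=0$ are
$$C_i(m,t)=\frac{\tri(m-c_it)+\tri(m+c_it)}{2c_i^2}.$$
The function $K=g^2C_2C_3$ has compact support because $c_2\neq c_3$. We define the viscosity by a Green--Kubo formula and correct the speed of sound:
\begin{equation}\label{gk}
\nu=\frac14\sum_{m\in\Z}\int_\R K(m,t)\,dt>0,\qquad c_\ep=1-\frac{\ep^2}2K(0,0).
\end{equation}
The fluctuation field of the fastest wave is
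\begin{equation}\label{field}
u^\ep(t,x)=\ell^{1/2}\,\psi_1^+\big(\ell^2\ep^{-2}t,\ \ell x+c_\ep\ell^2\ep^{-2}t\big).
\end{equation}

We use the following notion of solution \cite{GJ,GuJ,GP18}. For an even probability density $\iota$ and $\varphi\in C_c^\infty(\R;\R^n)$ let
$$B_\iota(u,\varphi)=-\int(\iota*\varphi)'\cdot M(\iota*u,\iota*u)\,dx .$$
Fix such an $\iota$ in $C_c^\infty$ and put $\iota_\delta=\delta^{-1}\iota(\cdot/\delta)$. A continuous distribution valued process $(u_t)_{t\geq0}$ is a \emph{stationary solution} of \eqref{sbe} if the following hold for all $\varphi$ and $T$.
\begin{enumerate}
\item[(E1)] For each $t$, $u_t$ is white noise.
\item[(E2)] There is a continuous process $A(\varphi)$ with $A_0=0$ such that, for $\delta\le1$ and $s\le t\le T$,
$$\E\Big|A_t-A_s-\int_s^tB_{\iota_\delta}(u_r,\varphi)dr\Big|^2\le C\delta(t-s).$$
\item[(E3)] The process $u_t(\varphi)-u_0(\varphi)-\nu\int_0^tu_s(\varphi'')ds-A_t(\varphi)$ is a martingale in the filtration of $u$, with bracket $2\nu t\|\varphi'\|_{L^2}^2$. The same holds for $(u_{T-t})_{t\le T}$ with $M$ replaced by $-M$.
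\end{enumerate}
For $n=1$ the derivative of the stationary Cole--Hopf solution of the KPZ equation has these properties \cite{GP18}.

\begin{theorem}\label{main}
There is $\kappa_0>0$ such that the following holds for $0<\kappa<\kappa_0$. As $\ep\to0$, the field $u^\ep$ converges in law in $C([0,T];\caD'(\R;\R^n))$, for every $T$, to the stationary solution of \eqref{sbe} with $\nu$ given by \eqref{gk}. This solution is unique in law.
\end{theorem}

\begin{remark}
All moments of $u^\ep_t(\varphi)$ are bounded, so the correlation functions converge too. For $n=1$ and $M\ne0$ the sound peak of \eqref{ham} therefore tends to the two point function of the stochastic Burgers equation, whose width grows as $t^{2/3}$ \cite{BQS}.
\end{remark}

\begin{remark}
The smallness of $a$ is the weak asymmetry familiar from stochastic models. The proof also uses that the harmonic part of $H$ has no dispersion, that the leading cubic term couples three different speeds, and that the mode under study is the fastest. It does not cover the nearest neighbour Fermi--Pasta--Ulam--Tsingou chain at a fixed temperature.
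\end{remark}

\section{Causality}

Throughout, $\ep$ is small and $\|\cdot\|_p$ is the norm of $L^p(\mu)$. Expectation and $L^2$ norm under $\mu_0$ are denoted by $\E_0$ and $\|\cdot\|_{(0)}$. We write $O_*(b)$ for a quantity whose $L^p(\mu)$ norm is at most $C_p\ell^{C_0}b$ for all $p<\infty$. The exponent $C_0$ may change from line to line, but it does not depend on $p$, $\kappa$ or the test functions. We choose $\kappa_0$ so that $\ell^{C_0}\le\ep^{-1/100}$ for the largest $C_0$ that occurs. The memory time, the thickness of the layer and the time horizon are
\begin{equation}\label{scales}
\tau=\lceil\ep^{-26/25}\rceil,\qquad d_0=\lfloor(1-c_2)\tau/2\rfloor,\qquad T_\ep=\ell^3\ep^{-2}.
\end{equation}

\subsection{The flow and the Gibbs measure}

We regard fields on the circle as periodic fields on $\R$ and put $\nabla f(x)=f(x+1)-f(x)$. Let $\sigma=\pm$ and $v=\sigma c_i$. For $f$ smooth or the indicator of an interval, the integral form of \eqref{newton} is
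\begin{equation}\label{duh}
\psi_i^\sigma(t)(f)=\psi_i^\sigma(0)(f(\cdot+vt))+\frac\sigma{\sqrt2}\sum_{j\in\Z}\int_0^t\nabla f(j+v(t-s))\,\partial_iV(R_j(s))\,ds .
\end{equation}
In particular, if $R^0$ denotes the extensions under the free flow and $\dot C=\operatorname{diag}(\partial_tC_i)$, then
\begin{equation}\label{volt}
R_j(t)=R_j^0(t)+\sum_{j'\in\Z}\int_0^t\dot C(j-j',t-s)V'(R_{j'}(s))\,ds .
\end{equation}
The kernel $\dot C(m,t)$ is bounded. For given $t$ it is nonzero for a bounded number of integers $m$, and all of them satisfy $|m|\le|t|+1$. The next lemma is proved in Appendix \ref{app:flow}.

\begin{lemma}\label{lem:flow}
Equations \eqref{duh} and \eqref{volt} define a flow for all $t\in\R$, and this flow preserves $\mu$.
\end{lemma}

Under $\mu$ the restrictions of $\psi$ to different cells are independent. On lengths of order $\tau$ this measure is close to the Gaussian one.

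\begin{lemma}\label{lem:comp}
Let $J$ be a set of at most $C\tau$ cells and let $\rho_J$ be the density of $\mu$ with respect to $\mu_0$ on $J$. Then $\|\rho_J-1\|_{(0)}\le C\ep\sqrt\tau$. If $P$ belongs to the Wiener chaos of bounded order and depends only on $J$, and $\caG$ is generated by a set of cells, then
$$\|P\|_p\le C_p\|P\|_{(0)},\qquad\big\|\E[P|\caG]-\E_0[P|\caG]\big\|_p\le C_p\,\ep\sqrt\tau\,\|P\|_{(0)} .$$
\end{lemma}

\begin{proof}
We have $|V(R)|\le C\ep|R|^3$. By the lower bound in \eqref{pot}, $e^{-2V(R_j)}$ times any polynomial in $R_j$ has bounded $\mu_0$ expectation. Hence a single cell has $\E_0\rho^2=1+O(\ep^2)$, and independence gives the first claim. The second follows from the Schwarz inequality and Gaussian hypercontractivity. For the third, let $J'\subset J$ consist of the cells which are not in $\caG$. The difference is at most $\|\rho_{J'}-1\|_{(0)}\E_0[P^2|\caG]^{1/2}$, and we apply the second claim to $\E_0[P^2|\caG]$.
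\end{proof}

\subsection{What the moving observer knows}

For an arbitrary offset $y_0$ put
$$x(t)=y_0+c_\ep t,\qquad w(t,y)=\psi_1^+(t,x(t)+y),\qquad |w|_*=\sup_{|y|\le2\ell^3}\Big|\int_0^yw\Big| .$$
All estimates will be uniform in $y_0$. The bound on $\rho_J$ gives $|w(t)|_*=O_*(1)$.

Let $\caG_t$ be generated by the configuration \emph{at time $t$} on the arc
$$I_t=\lfloor x(t)\rfloor+[-\lceil\ep^{-5/2}\rceil,\,d_0).$$
The configuration at time $t$ outside $I_t$ is independent of $\caG_t$. The next proposition shows that $\caG_t$ nevertheless determines the past of $w$, up to a negligible error.

\begin{proposition}\label{prop:causal}
Let $\tilde\psi$ be the solution obtained by resampling $\psi(t_0)$ outside $I_{t_0}$, and define $\tilde w$ accordingly. For all $N,p<\infty$ and $0\le t\le T_\ep$,
$$\big\|\,|w(t_0-t)-\tilde w(t_0-t)|_*\big\|_p\le C_{N,p}\,\ep^N .$$
\end{proposition}

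\begin{proof}
We use \eqref{duh} and \eqref{volt} backwards from $t_0$, and label the extensions by the elapsed time $t$. Let
$$\Pi(t)=1+\max_j\big(|R_j|+|\tilde R_j|+|R^0_j|+|\tilde R_j^0|\big)(t).$$
Both solutions are stationary, so each variable in the maximum has bounded moments of all orders. Since $\Lambda$ is a power of $\ep^{-1}$, we get $\|\Pi(t)\|_p\le C_p\ep^{-1/200}$. Thus, outside an event whose probability is smaller than any power of $\ep$,
\begin{equation}\label{good}
\ep\int_0^{T_\ep}\Pi\le\ep^{99/100}\,T_\ep\le\ep^{-51/50},\qquad\int_0^{T_\ep}\Pi^2\le\ep^{-3}.
\end{equation}

Let $d(x)$ be the distance from $x$ to the complement of $I_{t_0}$ in the circle, and put
$$\Theta(t)=\max_je^{(d(j)-t)_+}|R_j(t)-\tilde R_j(t)|,\qquad\Phi(t)=\ep\int_0^t\Pi(s)\Theta(s)\,ds .$$
We have $R_j^0(t)=\tilde R_j^0(t)$ when $d(j)>t+1$. On the support of the kernel in \eqref{volt} we have $(d(j)-t)_+\le(d(j')-s)_++1$. Moreover $|V''(R)|\le C\ep|R|$. Therefore $\Theta\le C\Pi+C\Phi$. On the event \eqref{good}, Gronwall's inequality gives $\Phi(T_\ep)\le\exp(C\ep^{-51/50})$.

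Every point $x$ within distance $2\ell^3$ of $x(t_0-t)$ has $d(x)\ge t+d_0/2$, because $(1-c_\ep)T_\ep\le C\ell^3$. Apply \eqref{duh} to the indicator of an interval of such points. The free terms for $\psi$ and $\tilde\psi$ agree, and the integral terms differ by at most $Ce^{-d_0/2}\Phi(T_\ep)$. As $d_0\ge c\,\ep^{-52/50}$, this is exponentially small. Outside the event \eqref{good} we use H\"older's inequality and $|w|_*=O_*(1)$.
\end{proof}

\section{Perturbative contributions}

We call $F(w)=f_0+\langle f_1,w\rangle+\langle f_2,w\otimes w\rangle$ \emph{admissible} if $f_1$ and $f_2$ are smooth, are supported in $|y_i|\le\ell^3$, and have $C^3$ norm at most $C\ell^{20}$. We write $DF(y)$ for the functional derivative and $\bar w(y)=\int_y^{y+1}w$.

The evolution of such observables will be described by the operator
\begin{equation}\label{gen}
\caL F=\caS F+\langle DF,i\omega w\rangle+\ell^{-1/2}\caN F,
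\end{equation}
where
$$\caS F=\operatorname{Tr}(\gamma D^2F)-\langle DF,\gamma w\rangle,\qquad\caN F=-\int\nabla DF\cdot M(\bar w,\bar w)\,dy .$$
Here $\gamma$ and $\omega$ are Fourier multipliers. With $\hat K_+(k)=\sum_m\int_0^\infty K(m,t)e^{-ik(m-t)}dt$ they are
\begin{align*}
\gamma(k)&=2\sin^2(k/2)\operatorname{Re}\hat K_+(k),\\
\omega(k)&=K(0,0)\Big(\frac{2\sin^2(k/2)}k-\frac k2\Big)-2\sin^2(k/2)\operatorname{Im}\hat K_+(k).
\end{align*}
The function $\gamma$ is even and $\omega$ is odd, and
\begin{equation}\label{symb}
|\gamma(k)-\nu k^2|\le Ck^4,\qquad|\omega(k)|\le C|k|^3 .
\end{equation}
In position space $\gamma$ is convolution with a bounded function of compact support. It is nonnegative (Lemma \ref{lem:gamma}), so $\caS$ is an Ornstein--Uhlenbeck generator. Its Dirichlet form is
$$\caE(F)=\E_0\langle DF,\gamma DF\rangle .$$

\begin{proposition}\label{prop:block}
Let $F$ be admissible and put
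$$\caM^F_{s,t}=F(w(t))-F(w(s))-\ep^2\int_s^t\caL F(w(r))\,dr .$$
Then $\caM^F_{s,t}=O_*(\ep^{2/5})$ if $|t-s|\le2\tau$. Moreover, for every $t_0$,
\begin{align}
\|\caM^F_{t_0+\tau,t_0+2\tau}\|_p&\le C_p\,\ep\sqrt{\tau\caE(F)}+C_p\ell^{C_0}\ep^{4/5},\label{size}\\
\E[\caM^F_{t_0+\tau,t_0+2\tau}\,|\,\caG_{t_0}]&=O_*(\ep^{6/5}).\label{drift}
\end{align}
\end{proposition}

The point of \eqref{drift} is that $\ep^{6/5}$ is much smaller than the drift over one block, which is of order $\ep^2\tau\sim\ep^{24/25}$. The rest of this section is the proof. By stationarity we take $t_0=0$. After an integer translation of the string, and a translation of $F$ by less than one, we may also take $x(0)=0$.

\subsection{The expansion}

Let $\eta(t)$ be $\psi(t)$ transported back to time zero by the free flow. We view $R_j^0(s)=(X^0_j,Y^0_j,Z^0_j)(s)$ as a linear functional of $\eta$, so that $R_j(s)=R_j^0(s)[\eta(s)]$. We view $F$ as a function of $\eta_1^+$. By \eqref{duh} a linear functional $P$ evolves as
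$$\frac d{ds}P[\eta(s)]=\sum_j\{P,R_j^0(s)\}\,V'(R_j(s)),$$
where the Poisson brackets that we need are
\begin{equation}\label{brackets}
\{R_{j'}^0(s'),R_j^0(s)\}=\dot C(j'-j,s'-s),\qquad\{\eta_1^+(f),X_j^0(s)\}=2^{-1/2}\nabla f(j-s).
\end{equation}

Let $V_\flat$ be the Taylor polynomial of $V$ of degree $20$, so that $|V'-V_\flat'|\le C\ep^{19}|R|^{20}$. Let $L_s$ be the derivation defined on linear functionals by $L_sP=\sum_j\{P,R_j^0(s)\}V_\flat'(R_j^0(s))$. For $0\le t'\le t\le2\tau$ put
$$J_k(s_k)=\int\mathbf 1\{s_k<\dots<s_1,\ t'<s_1<t\}\ L_{s_k}\cdots L_{s_1}F\ ds_1\cdots ds_{k-1}.$$
Iterating the equation of motion six times gives
\begin{equation}\label{dyson}
F[\eta(t)]-F[\eta(t')]=\sum_{k=1}^5\int_0^tJ_k(s)[\eta(0)]\,ds+\int_0^tJ_6(s)[\eta(s)]\,ds+O_*(\tau^6\ep^{19}).
\end{equation}
The remainder $J_6(s)[\eta(s)]$ is a polynomial in $O(\tau)$ cells of $\psi(s)$, and $\psi(s)$ has law $\mu$. Since the free flow preserves $\mu_0$, Lemma \ref{lem:comp} bounds its $L^p$ norm by $C_p\|J_6(s)\|_{(0)}$. Thus only Gaussian integrals have to be estimated.

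Each $L_{s_i}$ is a sum over the monomials of $V_\flat$, which we call \emph{vertices}. The monomials of $\ep g(X\cdot Y)Z$ are the \emph{triad} vertices. The others are:
\begin{itemize}
\item the cubic \emph{$M$-vertices}, which involve only $X$ and have coefficient $O(\ep^2)$;
\item quartic vertices, with coefficient $O(\ep^3)$;
\item vertices of degree $m\ge5$, with coefficient $O(\ep^{m-2})$.
\end{itemize}
For fixed times, the sums over $j$ have at most $C\ell^{C_0}$ terms. This gives the \emph{trivial bound}, in which each vertex costs $\tau$ times its coefficient. It is useless for triad vertices, since $\ep\tau>1$. The following bound is proved in Section \ref{sec:graphs}.

\begin{proposition}\label{prop:graphs}
Give a triad vertex the weight $\ep\tau^{1/2}$. Give any other vertex, of degree $m$ and with coefficient $\beta$, the weight $|\beta|\tau^{m/2}$. For every choice of vertices, the corresponding terms of $J_k(s)$ and of $\int_0^tJ_k(s)ds$ have $\|\cdot\|_{(0)}$ norm at most $C\ell^{C_0}$ times the product of the weights. Of the kernels of $F$, this uses only that they are bounded by a fixed power of $\ell$ and supported in $|y_i|\le3\ell^3$.
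\end{proposition}

By \eqref{scales} every weight is at most $C\ep^{2/5}$. Hence the terms of \eqref{dyson} with $k\ge3$ are $O_*(\ep^{6/5})$, and the remainder is $O_*(\tau\ep^{12/5})=O_*(\ep^{6/5})$. The whole increment is $O_*(\ep^{2/5})$. The only term which may exceed $O_*(\ep^{4/5})$ is the one with a single triad vertex,
\begin{equation}\label{noise}
\frac{\ep g}{\sqrt2}\sum_j\int_{t'}^t\nabla DF(j-s)\cdot Y_j^0(s)\,Z_j^0(s)\,ds .
\end{equation}

Next we return to the frame of $w$. Since $w(t,y)=\eta_1^+(t,y-(1-c_\ep)t)$, Taylor's formula gives
\begin{equation}\label{frame}
F(w(t))=F[\eta(t)]-\tfrac12\ep^2tK(0,0)\,\langle DF,\partial_yw\rangle[\eta(0)]+O_*(\ep^{6/5}).
\end{equation}
Here we applied the increment bound to $\langle DF,\partial_yw\rangle$ in order to evaluate it at time zero. The increment bound also applies to $\bar w(y)$, and the shift of frame changes $\bar w(y)$ by $O_*(\ep\sqrt\tau)$. Consequently
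\begin{equation}\label{LF}
\caL F(w(t))=\caL F(w(0))+O_*(\ep^{2/5}),\qquad0\le t\le2\tau .
\end{equation}
Since $\caL F=O_*(1)$, the first claim of Proposition \ref{prop:block} follows.

\subsection{First order}

From now on $t'=\tau$ and $t=2\tau$. As $\tau$ is an integer,
\begin{equation}\label{average}
\sum_j\int_\tau^{2\tau}f(j-s)\,ds=\tau\int f(y)\,dy .
\end{equation}
Under $\mu_0$ the fields $DF$, $Y^0$ and $Z^0$ are independent. Since $K$ has compact support, the second moment of \eqref{noise} is $2\ep^2\tau\caE(F)+O(\ell^{C_0}\ep^2)$. With Lemma \ref{lem:comp} this proves \eqref{size}.

We turn to \eqref{drift}. The first vertex $(j,s_1)$ always has $s_1\in[\tau,2\tau]$ and $j=s_1+O(\ell^3)$. So $Y_j^0(s_1)$, $Z_j^0(s_1)$ and the left moving part of $X_j^0(s_1)$ depend only on the initial data in $[3d_0/2,5\tau]$. They are \emph{independent of $\caG_0$}. On the other hand, $DF$ and the right moving part $2^{-1/2}\bar w(j-s_1)$ of $X_j^0(s_1)$ are $\caG_0$-measurable. Both statements also hold for points at a bounded distance from $(j,s_1)$.

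The conditional expectation of \eqref{noise} is thus obtained by replacing $Y^0_jZ^0_j$ with its mean under $\mu$. This mean involves a bounded number of cells. It vanishes under $\mu_0$, and its correction of order $\ep$ vanishes because the triad vertex is odd in $X$. So it is $O(\ep^2)$, and \eqref{noise} contributes $O_*(\ep^3\tau)$.

A single vertex of degree at least four contributes $O_*(\ep^3\tau)$ by the trivial bound. A single $M$-vertex gives
$$-2\ep^2\ell^{-1/2}\sum_j\int_\tau^{2\tau}\nabla DF(j-s)\cdot M(X_j^0(s),X_j^0(s))\,ds .$$
By Lemma \ref{lem:comp} we may take its conditional expectation under $\mu_0$, at the cost of $O_*(\ep^3\tau^{3/2})=O_*(\ep^{6/5})$. This replaces $M(X^0,X^0)$ by $\frac12M(\bar w,\bar w)$ plus a constant. The constant drops out because $\int\nabla DF=0$. By \eqref{average} the result is $\ep^2\tau\ell^{-1/2}\caN F$.

\subsection{Second order}

Consider first the terms with one triad vertex and one $M$-vertex. In their second moment, the $Y$ and $Z$ factors of the two triad vertices must be paired with each other. These two vertices are then a bounded distance apart, so only three of the four times range freely. Such terms are $O_*(\ep^3\tau^{3/2})$. All other terms of second order, except those with two triad vertices, are $O_*(\ep^4\tau^2)$ by the trivial bound.

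The term with two triad vertices has norm at most $C\ell^{C_0}\ep^2\tau$, so again we may condition under $\mu_0$. Let the second vertex be $(j-m,s_1-r)$ with $0<r<s_1$. The derivation $L_{s_2}$ acts on one of the three factors in \eqref{noise}.

If it acts on $DF$, then conditioning replaces the four slow fields by $C_2C_3(m,r)$. Using \eqref{average} and $K(m,r)=K(-m,-r)$ we get
$$\frac{\ep^2\tau}2\int dy\sum_m\int_0^\infty K(m,r)\operatorname{tr}(\nabla\otimes\nabla)D^2F(y,y-m+r)\,dr=\ep^2\tau\operatorname{Tr}(\gamma D^2F).$$

If it acts on $Y^0$, it produces $\ep g\,\dot C_2(m,r)$ times the field $X^0Z^0$ at the second vertex. Conditioning then replaces the two $Z$ fields by $C_3(m,r)$. The action on $Z^0$ gives $C_2\dot C_3$ in the same way. Both products have compact support, so only the right moving part of $X^0$ survives the conditioning. The sum of the two contributions is
$$\frac{\ep^2\tau}2\int dy\,\nabla DF(y)\cdot\sum_m\int_0^\infty\partial_rK(m,r)\,\bar w(y-m+r)\,dr .$$
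After an integration by parts in $r$ this equals $\ep^2\tau\langle DF,bw\rangle$, where
$$b(k)=2iK(0,0)\frac{\sin^2(k/2)}k-2\sin^2(k/2)\hat K_+(k)=-\gamma(k)+i\omega(k)+\tfrac i2K(0,0)k .$$
The last term is cancelled by the change of frame \eqref{frame}. Altogether
$$\E[F(w(2\tau))-F(w(\tau))\,|\,\caG_0]=\ep^2\tau\,\caL F(w(0))+O_*(\ep^{6/5}),$$
and \eqref{LF} yields \eqref{drift}. This proves Proposition \ref{prop:block}. \qed

\section{Iteration}

We say that a random variable $G$ is \emph{known at time $t_0$} if it is built from variables $F(w(s))$ and $\caL F(w(s))$, with $F$ admissible and $0\le s\le t_0\le T_\ep$. The allowed operations are sums over blocks, integration in $s$, products of a bounded number of factors and composition with fixed Lipschitz functions. Integration by parts in the kernels shows that $F$ and $\caL F$ are Lipschitz for $|\cdot|_*$, with local constant $C\ell^{C_0}(1+|w|_*)^2$. Proposition \ref{prop:causal} and Jensen's inequality therefore give, for every $N$,
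\begin{equation}\label{known}
G=\E[G\,|\,\caG_{t_0}]+O_*(\ep^N).
\end{equation}

\begin{proposition}\label{prop:mart}
Let $F$ be admissible, $0\le s\le t\le T_\ep$, and let $G=O_*(1)$ be known at time $s$. Then
\begin{align}
|\E[G\caM^F_{s,t}]|&\le C\ep^{1/5},\label{m1}\\
\|\caM^F_{s,t}\|_p+\Big\|\ep^2\int_s^t\caS F(w(r))dr\Big\|_p&\le C_p\big(\ep\sqrt{(t-s)\caE(F)}+\ep^{1/5}\big).\label{m2}
\end{align}
\end{proposition}

\begin{proof}
Put $t_i=s+i\tau$ and $m_i=\caM^F_{t_i,t_{i+1}}$. The first block and the incomplete last block are $O_*(\ep^{2/5})$, and we discard them. There remain $n_0\le(t-s)/\tau\le\ell^3\ep^{-24/25}$ blocks. For each of them, \eqref{known} at time $t_{i-1}$ and \eqref{drift} give $|\E[Gm_i]|\le C\ell^{C_0}\ep^{6/5}$. Since $\frac65-\frac{24}{25}=\frac6{25}$, this proves \eqref{m1}.

For \eqref{m2} we use the inequality \cite{Rio}
$$\|S+m\|_p^2\le\|S\|_p^2+(p-1)\|m\|_p^2\qquad\text{if }p\ge2\text{ and }\E[m|S]=0 .$$
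Sum the even and the odd blocks separately. The partial sum $S$ which precedes $m_i$ is then known at time $t_{i-1}$. Replace $S$ by $\E[S|\caG_{t_{i-1}}]$ and $m_i$ by $m_i-\E[m_i|\caG_{t_{i-1}}]$. By \eqref{known} and \eqref{drift} we obtain
$$\|S+m_i\|_p\le\big(\|S\|_p^2+4p\|m_i\|_p^2\big)^{1/2}+C_p\ell^{C_0}\ep^{6/5}.$$
Hence the full sum is bounded by $C_p\sqrt{n_0}\max_i\|m_i\|_p+C_pn_0\ell^{C_0}\ep^{6/5}$. With \eqref{size} this is the bound on $\caM^F_{s,t}$.

The map $\psi(t,x)\mapsto\psi(-t,-x)$ preserves \eqref{newton} and $\mu$. So the process $(r,y)\mapsto w(s+t-r,-y)$ has the law of $w$ with another offset $y_0$. Under $y\mapsto-y$ the operator $\caS$ is invariant, while the other two terms of \eqref{gen} change sign. The bound just proved therefore also holds for
$$F(w(s))-F(w(t))-\ep^2\int_s^t(2\caS-\caL)F(w(r))\,dr .$$
Adding this to $\caM^F_{s,t}$ leaves $-2\ep^2\int_s^t\caS F$.
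\end{proof}

The last step is the forward--backward argument of \cite{GuJ}. To make use of it we need enough damping at all wave numbers.

\begin{lemma}\label{lem:gamma}
There is $c>0$ such that $\gamma(k)\ge c\sin^2(k/2)(1+k^2)^{-2}$.
\end{lemma}

\begin{proof}
Poisson summation gives
$$2\operatorname{Re}\hat K_+(k)=\frac{g^2}{4c_2^2c_3^2}\sum_{v=\pm c_2}\sum_{v'=\pm c_3}\sum_{l\in\Z}\frac{\widehat\tri(k')\,\widehat\tri(k'')}{|v-v'|},$$
where $\widehat\tri(k)=4k^{-2}\sin^2(k/2)$, and $k',k''$ solve $k'+k''=k+2\pi l$ and $vk'+v'k''=k$. All terms are nonnegative. Keep those with $v=c_2$, $v'=-c_3$ and $l=0,1,2$. Raising $l$ by one shifts $k'$ and $-k''$, modulo $2\pi$, by $\vartheta=2\pi c_3/(c_2+c_3)\in(0,\pi)$. So each of $k'$ and $k''$ is close to $2\pi\Z$ for at most one of the three values of $l$. For a remaining value the term is at least $c(1+k^2)^{-2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

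In this section time is macroscopic and ranges over a fixed interval $[0,T]$. We regard functions of $w$ as functions of $u=\ell^{1/2}w(\ell\,\cdot)$, and we put
$$\gamma_\ell(k)=\ell^2\gamma(k/\ell),\qquad\chi(k)=\frac{\sin(k/2\ell)}{k/2\ell}.$$

The observable $F=u(\varphi)$ is admissible. A change of variables shows that $\ell^{3/2}\caN F=B_{\iota^\ell}(u,\varphi)$, where $\iota^\ell$ is the uniform density on $|x|\le1/2\ell$, with Fourier transform $\chi$. Together with \eqref{symb} this gives
\begin{equation}\label{decomp}
u^\ep_t(\varphi)=u_0^\ep(\varphi)+\nu\int_0^tu_r^\ep(\varphi'')dr+A^\ep_t+m^\ep_t+O(\ell^{-1})
\end{equation}
in every $L^p$, where
$$A^\ep_t=\int_0^tB_{\iota^\ell}(u^\ep_r,\varphi)dr,\qquad m_t^\ep=\caM^F_{0,\ell^2\ep^{-2}t}.$$
Also $\ell^2\caE(F)\to\nu\|\varphi'\|_{L^2}^2$.

\subsection{The nonlinear term}

Let $B$ be $B_{\iota^\ell}$ or $B_{\iota^\ell}-B_{\iota_\delta}$, with $\delta$ fixed. It belongs to the second Wiener chaos; let $b$ be its kernel as a function of $u$. We claim that, with $\theta=t-s$,
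\begin{equation}\label{kv}
\Big\|\int_s^tB(u_r^\ep)dr\Big\|_p^2\le C_p\,\theta\int\frac{|\hat b(k_1,k_2)|^2\,dk_1dk_2}{\theta^{-1}+\gamma_\ell(k_1)+\gamma_\ell(k_2)}+O(\ell^{-2}).
\end{equation}

As a function of $w$, $B$ has a uniformly Lipschitz kernel supported in $[-C\ell,C\ell]^2$. We first mollify this kernel on the scale $\ell^{-2}$. This changes $B$ by $O(\ell^{-1})$ in $L^p$ and does not increase $|\hat b|$. Next we put $Q=\int_0^\theta e^{r\ell^2\caS}B\,dr$. On the second chaos, $-\ell^2\caS$ is multiplication by $\Sigma=\gamma_\ell(k_1)+\gamma_\ell(k_2)\geq0$. So the kernel of $Q$ has $H^5$ norm at most $C\ell^{11}$.

Since $\gamma$ has a bounded kernel of compact support, the exponential series shows that a smooth cutoff at $|y_i|\le\ell^3$ changes the kernel of $Q$ by $O(e^{-\ell})$. After this cutoff $Q$ is admissible. Now write $B=e^{\theta\ell^2\caS}B-\ell^2\caS Q$. We bound the first term by Lemma \ref{lem:comp} and the second by \eqref{m2}. Then \eqref{kv} follows from
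$$\theta^2e^{-2\theta\Sigma}+\theta\,\Sigma^{-1}(1-e^{-\theta\Sigma})^2\le C\theta\,(\theta^{-1}+\Sigma)^{-1}.$$

Let $k_0=k_1+k_2$. The kernel of $B_\iota$ is $k_0\hat\varphi(k_0)\hat\iota(k_0)\hat\iota(k_1)\hat\iota(k_2)$, contracted with a constant tensor. The factor $k_0\hat\varphi(k_0)$ decays rapidly, so we fix $k_0$ and integrate over $k_1$. By symmetry we assume $|k_1|\ge|k_2|$. Lemma \ref{lem:gamma} reads
$$\gamma_\ell(k)\ge c\,k^2\chi(k)^2(1+k^2/\ell^2)^{-2}.$$
For $B=B_{\iota^\ell}$ we split the integral in \eqref{kv} into three regions.

\smallskip\noindent(i) If $|k_1|\le\ell$, the integral is at most $C\int(\theta^{-1}+k_1^2)^{-1}dk_1\le C\theta^{1/2}$.

\smallskip\noindent(ii) If $|k_1|>\ell$ and $|k_2|\ge|k_1|/2$, then $\chi(k_1)^2$ and $\chi(k_2)^2$ are at most $C\ell^2k_1^{-2}$. The integral is at most
$$C\int_\ell^\infty\min(\ell^{-2},\theta\ell^4k^{-4})\,dk\le C\min(\ell^{-1/2}\theta^{1/4},\ell\theta).$$
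This is at most $C\theta^{1/2}$, and it tends to zero as $\ell\to\infty$.

\smallskip\noindent(iii) If $|k_1|>\ell$ and $|k_2|<|k_1|/2$, then $\ell<|k_1|<2|k_0|$. By the decay of $\hat\varphi$ this region contributes at most $C\theta/\ell$.

\smallskip
For $B=B_{\iota^\ell}-B_{\iota_\delta}$ the regions (ii) and (iii) contribute $o(1)$ as $\ell\to\infty$, since $\hat\iota_\delta$ decays rapidly. In region (i) the two products of mollifiers differ by at most $C\min(1,\delta|k_1|)$ once $\ell\ge1/\delta$. There the integral is at most $C\int\min(k^{-2},\delta^2)dk\le C\delta$. We conclude that
\begin{gather}
\|A_t^\ep-A_s^\ep\|_p\le C_p(\theta^{3/4}+\ell^{-1}),\label{A1}\\
\limsup_{\ep\to0}\Big\|A^\ep_t-A^\ep_s-\int_s^tB_{\iota_\delta}(u^\ep_r,\varphi)dr\Big\|_2^2\le C\delta\theta .\label{A2}
\end{gather}

\subsection{Tightness and limit points}

By \eqref{m2}, \eqref{decomp} and \eqref{A1}, the increments of $u^\ep(\varphi)$, $A^\ep$ and $m^\ep$ over a time $\theta$ have $L^p$ norm at most $C_p(\theta^{1/2}+\ep^\kappa)$. By the equation of motion they are also bounded by $C_p\ep^{-3}\theta$. We use the first bound for $\theta\ge\ep^6$ and the second otherwise. This gives the bound $C_p\theta^{\kappa/6}$ for every $p$, so the three processes are tight by Kolmogorov's criterion. Tightness of $u^\ep(\varphi)$ for all $\varphi$ implies tightness of $u^\ep$ \cite{Mi,Fo}.

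Let $(u,A,m)$ be a limit point. Property (E1) follows from Lemma \ref{lem:comp}, and (E2) from \eqref{A2}. In particular $A$ is adapted to $u$. Let $G$ be a bounded Lipschitz function of finitely many variables $u^\ep_{s_i}(\varphi_i)$ with $s_i\le s$. By \eqref{m1} we have $\E[G(m^\ep_t-m^\ep_s)]\to0$. Since all moments are bounded, $m$ is a martingale.

To find its bracket, note that $F^2$ is admissible and that $\caL F^2=2F\caL F+2\caE(F)$. Put $b_r=\ell^2\caL F(u^\ep_r)$, and let $n^\ep$ be defined like $m^\ep$ with $F^2$ in place of $F$. Expanding the square gives the identity
\begin{multline*}
(m^\ep_t-m^\ep_s)^2-2\ell^2\caE(F)(t-s)\\=n_t^\ep-n_s^\ep-2u_s^\ep(\varphi)(m^\ep_t-m^\ep_s)-2\int_s^tb_r\,(m^\ep_t-m^\ep_r)\,dr .
\end{multline*}
Multiply by $G$ and take expectations. The variable $Gb_r$ is $O_*(1)$ and is known at the microscopic time corresponding to $r$. So every term on the right tends to zero by \eqref{m1}. Thus $m$ has bracket $2\nu t\|\varphi'\|_{L^2}^2$.

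Finally, $u^\ep(T-t,-x)$ has the law of $u^\ep$ with another offset $y_0$, and spatial reflection changes the sign of $M$ in \eqref{sbe}. This gives the second half of (E3). So every limit point is a stationary solution. The following lemma, proved in Appendix \ref{app:uniq}, finishes the proof of Theorem \ref{main}. \qed

\begin{lemma}\label{lem:uniq}
If $M$ is totally symmetric, any two stationary solutions of \eqref{sbe} have the same law.
\end{lemma}

\section{Proof of Proposition \ref{prop:graphs}}\label{sec:graphs}

We call the factors of a vertex its \emph{legs}. A term of $J_k$ has vertices at points $(j_i,s_i)$, $1\le i\le k$. One leg of each vertex is joined by a bracket \eqref{brackets} either to $F$ or to a leg of a vertex with a smaller index. Following the brackets back to $F$ shows that all $|j_i|\le3\tau$. We may therefore compute on the line instead of the circle.

Split every leg into its right and left moving parts. A leg at $(j,s)$ then has a velocity $v\in\{\pm c_1,\pm c_2,\pm c_3\}$, and we give it the \emph{label} $j-vs$.

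Square the term and apply Wick's theorem. The result is a finite sum over graphs on $2k$ vertices, whose edges are brackets and covariances. An edge is \emph{external} if it joins a vertex to one of the two copies of $F$, and \emph{internal} if it joins two legs of vertices. After the variables of $F$ have been integrated out, the integrand of a graph is bounded by $C\ell^{C_0}$ times the product of the coefficients. It vanishes unless the following two conditions hold.
\begin{enumerate}
\item[(a)] The two legs of each internal edge have the same velocity, and their labels differ by at most one.
\item[(b)] The leg of each external edge has label $O(\ell^3)$.
\end{enumerate}

Consider the connected components formed by the vertices and the internal edges. Each has at least one external edge which is a bracket. Suppose that some component has no other external edge. Sum over the integer translations of this component in space. Only that bracket changes, and $\sum_j\nabla f(j-s)=0$. So such a graph vanishes, and we may assume that every component has at least two external edges.

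Let $E\subset(\R^2)^{2k}$ be the linear space of vertex positions for which the two labels in (a) are equal and the labels in (b) are zero. Only finitely many such linear systems occur. Hence the support of the integrand lies within distance $C\ell^3$ of $E$, and it is covered by $C\ell^{C_0}\tau^{\dim E}$ unit cubes. The same quantity bounds the sums over the $j_i$ and the integrals over the $s_i$, whether or not $s_k$ is kept fixed. It remains to show that
\begin{equation}\label{dim}
\dim E\le\sum_{\text{triad vertices}}\frac12+\sum_{\text{other vertices}}\frac{m_i}2,
\end{equation}
where $m_i$ is the degree of the vertex $i$.

Impose $s_i=0$ at every vertex which is not a triad vertex. Each such condition lowers the dimension by at most one. On the remaining subspace, every vertex has two properties: its labels determine its position, and any one of its labels is determined by the others. For a vertex with $s_i=0$ this is clear, since all its labels equal $j_i$. At a triad vertex the three velocities are distinct. So any two labels determine the position, and hence the third label.

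Take a component with $k'$ vertices and $e\ge2$ external edges, and choose a rooted spanning tree in it. Suppose that the labels of the internal edges outside the tree are given. Going from the leaves towards the root, we determine the label of every tree edge, and then all the positions. The dimension contributed by the component is thus at most the number of internal edges outside the tree, which is
$$\frac12\Big(\sum_im_i-e\Big)-(k'-1)\le\sum_i\Big(\frac{m_i}2-1\Big).$$
Summing over the components and restoring one dimension for each condition $s_i=0$ gives \eqref{dim}. Every vertex of the original term occurs twice in the graph, so taking the square root proves the proposition. \qed

\appendix

\section{Proof of Lemma \ref{lem:flow}}\label{app:flow}

Here $\ep$ is fixed. A primitive of $\psi(0)$ is continuous, hence so is $R^0(t)$. The kernel in \eqref{volt} is bounded, and $V'$ is bounded and Lipschitz. So \eqref{volt} has a unique continuous solution, and \eqref{duh} then defines $\psi(t)$, again with a continuous primitive. Uniqueness gives the flow property.

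Replace $e_j$, in \eqref{newton} and in the definitions of $R_j$ and $\mu$, by its Fourier series truncated at order $N$. The higher modes then evolve freely, which preserves their white noise law. The lower modes solve a finite dimensional equation $\dot\psi=\mathcal J\operatorname{grad}H_N$, where $\mathcal J=\operatorname{diag}(\mp c_i\partial_x)$ is constant and antisymmetric and $H_N=\frac12\|\psi\|_{L^2}^2+\sum_jV(R_j)$. By Liouville's theorem and conservation of $H_N$, the truncated Gibbs measure is invariant.

Let $N\to\infty$. The free extensions converge in $L^2(\mu_0)$, uniformly in $t$. The truncated kernels in \eqref{volt} are partial Fourier sums of translates of the periodized function $\tri'$, so they converge in $L^2_{\rm loc}(dt)$. By the Schwarz and Gronwall inequalities, $R_j(t)$ converges in $L^2(\mu_0)$, locally uniformly in $t$. Hence so does $\psi(t)(f)$ for smooth $f$. The Gibbs densities are uniformly bounded and converge in probability. Thus the invariance passes to the limit. \qed

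\section{Proof of Lemma \ref{lem:uniq}}\label{app:uniq}

Uniqueness is proved in \cite{GP18} for $n=1$, and in \cite{GP20} for all $n$ on the circle. For completeness we give the argument for all $n$ on the line. The method is that of \cite{GP20,GPP}, with the weighted estimate of \cite{LY}.

Let $\caC$ be the space of polynomials in finitely many variables $u(\varphi)$. On $L^2$ of white noise, let $\mathsf N$ be the number operator and $\mathsf L$ the generator of \eqref{sbe} with $M=0$. Fix $\lambda>0$ and put $\|F\|_{\pm}=\|(\lambda-\mathsf L)^{\pm1/2}F\|_{L^2}$.

\smallskip\noindent(a) \emph{The resolvent equation.}
For $F\in\caC$ let $\mathsf G^\delta F=B_{\iota_\delta}(u,DF)$. By the total symmetry of $M$ we have $\mathsf G^\delta=\mathsf G_+^\delta-(\mathsf G_+^\delta)^*$. Here $\mathsf G^\delta_+$ maps the element of the $m$th chaos with kernel $f$ to the element whose kernel is a constant times the symmetrization of
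$$m\,k_0\,\hat\iota(\delta k_0)\hat\iota(\delta k_1)\hat\iota(\delta k_2)\,M\hat f(k_0,k_3,\dots,k_{m+1}),\qquad k_0=k_1+k_2 .$$
Pair this with an element $F'$ of the $(m+1)$th chaos, and apply the Schwarz inequality in $k_1$, at fixed $k_0$, with the weight $(m+1)^{-1}+k_1^2$. Using the symmetry of both kernels we get
\begin{equation}\label{sector}
|\langle F',\mathsf G_+^\delta F\rangle|\le C(m+1)^{3/4}\|F'\|_+\|F\|_+,
\end{equation}
uniformly in $\delta\ge0$. Put $\mathsf G=\mathsf G^0$. By dominated convergence, $\|(\mathsf G^\delta-\mathsf G)F\|_-\to0$ for $F\in\caC$.

Let $h\in\caC$. By the Lax--Milgram theorem, the equation $(\lambda-\mathsf L-\mathsf G)F=h$ projected on the chaoses of order at most $m_1$ has a solution $F=\sum F_m$. Test it with $\mathsf W^2F$, where $\mathsf W=\max(\mathsf N,m_0)$. By antisymmetry and \eqref{sector},
$$|\langle\mathsf W^2F,\mathsf GF\rangle|\le\sum_{m\ge m_0}(2m+1)|\langle F_{m+1},\mathsf G_+F_m\rangle|\le Cm_0^{-1/4}\|\mathsf WF\|_+^2 .$$
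For large $m_0$ this gives $\|\mathsf WF\|_+\le2\|\mathsf Wh\|_-$, uniformly in $m_1$. A weak limit $F$ solves the full equation and has $\|\mathsf WF\|_+<\infty$. Approximate it in this norm by $F^i\in\caC$. By \eqref{sector},
\begin{equation}\label{core}
\|F^i-F\|_{L^2}\to0,\qquad\|(\lambda-\mathsf L-\mathsf G)F^i-h\|_-\to0 .
\end{equation}

\smallskip\noindent(b) \emph{It\^o's formula.}
Let $u$ be a stationary solution and put $A_t^\delta=\int_0^tB_{\iota_\delta}(u_r,\varphi)dr$. We have $\|B_{\iota_\delta}\|_{L^2}\le C\delta^{-1/2}$. Combining this with (E2) at scale $\theta^{1/2}$ shows that the increments of $A$ and $A^\delta$ over a time $\theta$ are $O(\theta^{3/4})$ in $L^2$. By interpolation, those of $A-A^\delta$ are $O(\delta^{1/10}\theta^{7/10})$. By (E1) and (E3), the increments of $P(u_t)$ are $O(\theta^{2/5})$ in $L^2$ for every $P\in\caC$.

Since $\frac7{10}+\frac25>1$, the Young integral $\int P(u)\,dA$ exists in $L^1$ and is the limit of $\int P(u)\,dA^\delta$. Moreover $A$ has zero quadratic variation. It\^o's formula then shows that
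\begin{equation}\label{ito}
P(u_t)-P(u_0)-\lim_{\delta\to0}\int_0^t(\mathsf L+\mathsf G^\delta)P(u_s)\,ds
\end{equation}
is a martingale with second moment $2t\langle P,-\mathsf LP\rangle$. Adding the same formula for the reversed process gives $\|\int_0^t\mathsf LP(u_s)ds\|_{L^2}\le C\sqrt t\,\|P\|_+$. Since $(\lambda-\mathsf L)\caC$ is dense in $L^2$, it follows that
\begin{equation}\label{trick}
\Big\|\int_0^tf(u_s)\,ds\Big\|_{L^2}\le C_t\|f\|_-\qquad\text{for all }f\in L^2 .
\end{equation}

\smallskip\noindent(c) \emph{Conclusion.}
Take $P=F^i$ in \eqref{ito} and use \eqref{core} and \eqref{trick}. In the limit, $F(u_t)-\int_0^t(\lambda F-h)(u_s)ds$ is a martingale. Therefore
$$\E\Big[\int_0^\infty e^{-\lambda t}h(u_{s+t})\,dt\ \Big|\ u_r,\ r\le s\Big]=F(u_s),$$
where $F$ depends only on $h$ and $\lambda$. By (E1) this extends to all $h\in L^2$. Uniqueness of the Laplace transform and continuity of the paths now determine the finite dimensional distributions of $u$, by induction on the number of times. \qed

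\end{document}
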